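# An intermediate phase for the Ising model on self-similar isoradial graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** The $Z$-invariant Ising model has one critical point on every isoradial graph, periodic or not. For other couplings, the Harris–Luck criterion predicts the same behavior, with Onsager's exponents, when the geometric fluctuations of the graph are small. We prove that this prediction is false outside the perturbative regime. We construct a self-dual, linearly repetitive isoradial graph on which all patch counts fluctuate as little as on a periodic lattice. With equal couplings, its Ising model has power-law correlations on a whole interval of temperatures, and the scaling dimension of the spin can be made arbitrarily close to any number in $(0,1)$. A second graph, with exactly the same finite patches, has a different critical temperature. We also prove that an intermediate phase occurs for a positive proportion of all balanced two-letter substitution rules, uniformly in their size.

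## 1. Introduction

Three lines of work suggest that the planar Ising model does not depend much on the periodicity of the graph.

- With Baxter's couplings [Bax], the model is solvable on all isoradial graphs. De Tilière [dT] writes its inverse Kasteleyn operator in terms of a massive Green function, whose mass vanishes at a single value of the elliptic parameter; see also [BdTR]. At that value, spin correlations have Onsager's exponent [CIM].
- On doubly periodic planar graphs, with arbitrary ferromagnetic couplings, there is again a single critical point [Li, CD].
- Following Harris [Har] and Tracy [Tra], Luck [Luc] attaches to an aperiodic structure a *wandering exponent* $\omega$: the total coupling in a volume $V$ fluctuates like $V^\omega$. For a substitution, $\omega=\log|\lambda_2|/\log\lambda_1$, where $\lambda_1,\lambda_2$ are the leading eigenvalues of its matrix. The planar Ising model is predicted to be in Onsager's class when $\omega<1/2$. Simulations with equal couplings on Penrose tilings agree [ON, SJR]; see the survey [GB].

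The argument behind the criterion is perturbative, but it is routinely applied to equal couplings on a tiling, where there is no small parameter. In this global form it asserts that, if $\omega<1/2$, correlations are algebraic at exactly one temperature. At that temperature, the total spin $S_\Lambda$ of a square $\Lambda$ of side $R$ should satisfy $\langle S_\Lambda^2\rangle=R^{4-2x+o(1)}$ with $x=1/8$.

Our main contribution is to disprove this statement, on graphs that the $Z$-invariant model cannot distinguish from the triangular lattice.

Index the upward triangles of the triangular lattice by $\mathbb Z^2$. Given a word $w\in\{A,B\}^{\mathbb Z^2}$, let $\mathsf G(w)$ be obtained by replacing each triangle with letter $B$ by a three-legged star. This graph is isoradial. We give all its edges the same coupling $\beta$, and denote the free and plus states by $\langle\cdot\rangle^0$ and $\langle\cdot\rangle^+$. The critical points of the triangular and hexagonal lattices are
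$$\beta_{\rm tri}=\tfrac14\log 3,\qquad \beta_{\rm hex}=\tfrac12\log(2+\sqrt3).$$
For every $w$, correlations decay exponentially when $\beta<\beta_{\rm tri}$, and the magnetization is uniformly positive when $\beta>\beta_{\rm hex}$; see Section 2.1. Throughout, $I=[\beta_1,\beta_2]$ is an **arbitrary** compact subinterval of $(\beta_{\rm tri},\beta_{\rm hex})$.

**Section 3: Robust substitutions.** We give a finite combinatorial condition on a substitution rule which forces two-sided power-law bounds for all $\beta\in I$; see Theorem 3.

**Section 4: A self-dual quasicrystal.** Applying it to an explicit rule gives the following.

**Theorem 1.** *Let $x\in(0,1)$ and $\delta>0$. There are two words $w_A,w_B$, generated by the same primitive substitution, such that $\mathsf G_A=\mathsf G(w_A)$ and $\mathsf G_B=\mathsf G(w_B)$ have the following properties.*

1. *The two graphs have the same finite patches, and so do their duals after a half-turn. They are linearly repetitive: each patch of diameter $r\ge1$ occurs in every square of side $Cr$.*
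2. *For every function $\varphi$ of finitely many letters, there are constants $\bar\varphi$ and $C_\varphi$ such that, for $w\in\{w_A,w_B\}$ and every finite $\Lambda\subset\mathbb Z^2$,*
$$\Bigl|\sum_{z\in\Lambda}\bigl(\varphi(w_{z+\cdot})-\bar\varphi\bigr)\Bigr|\le C_\varphi|\partial\Lambda| .$$
*The sum is exactly zero on every tile of sufficiently high level. Each word agrees with a periodic word outside a set of arbitrarily small density.*
3. *There are $c,C>0$ such that on both graphs, for every $\beta\in I$ and every square $\Lambda$ of side $R\ge1$,*
$$c\,R^{4-2x-\delta}\le\langle S_\Lambda^2\rangle^0\le\langle S_\Lambda^2\rangle^+\le C\,R^{4-2x+\delta}.$$
4. *For every $\beta\in I$, the Gibbs measure is unique on $\mathsf G_B$ and is not unique on $\mathsf G_A$.*

Point 2 is the bound satisfied by a periodic lattice. It holds for all local observables, not only for the density of couplings. By Point 3 with $\delta$ small, the mean magnetization is zero and the susceptibility per vertex is infinite throughout $I$.

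The lower bound persists for larger $\beta$ by monotonicity. Taking $x<1/8$ thus shows that Onsager's exponent also fails at the point where $\mathsf G_B$ orders. By Point 4, the critical temperature is not determined by the set of finite patches.

**Section 5: Random substitutions.** Call a rule *balanced* if it sends each of the two letters to a $b\times b$ array with equally many $A$'s and $B$'s. Its matrix has $\lambda_2=0$, the most favorable value for the criterion. Each rule generates words as in Section 2.3, where an integer $\ell$ fixes the size of the elementary tile.

**Theorem 2.** *There is $c_0>0$ such that, for every large even $b$, a proportion at least $c_0$ of the balanced rules has the following property. There is $\gamma>0$ such that, for every $I$, every sufficiently large admissible $\ell$, and every word generated by the rule,*
$$c\,R^{2+\gamma}\le\langle S_\Lambda^2\rangle^0\le\langle S_\Lambda^2\rangle^+\le C\,R^{4-\gamma}$$
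*for all $\beta\in I$ and all squares $\Lambda$ of side $R\ge1$.*

Section 6 gives versions for arbitrarily weak modulations of $\mathbb Z^2$, for percolation and for Potts models.

*Connection to earlier work.* Gallone and Mastropietro [GM] prove irrelevance of a fixed smooth quasi-periodic modulation of small enough amplitude. Our results are consistent with the criterion in that perturbative sense, because our elementary tile must grow as the amplitude decreases. Vieira [Vie] argued by renormalization that, in XXZ chains, strong aperiodicity can be relevant when weak aperiodicity is not.

Interlacing primal and dual networks at all scales is in the spirit of Häggström and Mester [HM]. Distinct critical probabilities on unimodular random graphs were exhibited by Beringer, Pete and Timár [BPT]. The recursion $\varepsilon\mapsto C\varepsilon^2$ that we use is classical [ACCFR, CCD]. What is new here is that the primal and dual recursions can run simultaneously in one primitive substitution whose tiles have identical patch counts.

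We do not decide the case of the Penrose tiling itself. Theorem 1 shows that Onsager behavior there cannot follow from self-similarity, repetitivity and bounds on fluctuations alone.

## 2. Preliminaries

### 2.1 The graphs $\mathsf G(w)$

We use linear coordinates in which the upward triangles are $\{z,z+e_1,z+e_2\}$, $z\in\mathbb Z^2$. Distances are taken in the sup norm of these coordinates. Squares are axis-parallel, and are half-open when we count their vertices.

The corners of an upward triangle and the centers of the three adjacent downward triangles form a hexagon. These hexagons tile the plane, and each can be cut into three lozenges in two ways. The two choices correspond to the triangle and the star. The resulting lozenge tiling is the diamond graph of $\mathsf G(w)$, which is therefore isoradial. Each lozenge contains one edge and its dual.

Duality exchanges triangles and stars. Let a bar exchange $A$ and $B$, and set $w^\dagger_z=\overline{w_{-z}}$. Then
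$$\mathsf G(w)^*\ \text{ is the image of }\ \mathsf G(w^\dagger)\ \text{ under a half-turn.}\tag{1}$$

With $Z$-invariant couplings, summing over the centers of the stars gives the homogeneous triangular model, whatever $w$ is [Bax]. With equal couplings, the same summation leaves couplings $\beta$ on $A$-triangles, and
$$\beta'=\tfrac14\log(2\cosh2\beta-1)\le\beta$$
on $B$-triangles. Since $\beta'>\beta_{\rm tri}$ exactly when $\beta>\beta_{\rm hex}$, Griffiths' inequality gives the behavior outside $[\beta_{\rm tri},\beta_{\rm hex}]$ stated in the introduction.

### 2.2 The random-cluster representation

For a finite edge set $F$, let $\phi_F^\xi$ be the random-cluster measure with $q=2$, $p=1-e^{-2\beta}$ and boundary condition $\xi$. We use the following standard facts [Gri]: the FKG inequality, the domain Markov property, monotonicity in $\beta$ and $\xi$, and planar duality. We also use the Edwards–Sokal identities, which express spin correlations as connection probabilities. Estimates on $\langle\cdot\rangle^0$ and $\langle\cdot\rangle^+$ are proved uniformly in large finite volumes and then passed to the limit.

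The only other input on the model is sharpness.

**Fact** ([DRT]). *On the hexagonal lattice with $\beta<\beta_{\rm hex}$, the wired measure on a ball of radius $n$ connects the center to the boundary with probability at most $e^{-cn}$, for some $c=c(\beta)>0$.*

An *$A$-path* is a path of open edges. A *$B$-path* is a path of duals of closed edges. Paths of different types never meet, and two paths of the same type that meet share a vertex.

For a closed region $U$, let $E(U)$ be the set of edges whose lozenge lies in $U$. For an event $\mathcal E$ depending on $E(U)$, set
$$\operatorname{err}_U(\mathcal E)=\max_\xi\ \phi^\xi_{E(U)}(\mathcal E^c).$$
By the domain Markov property, this bounds the conditional probability of $\mathcal E^c$ in any larger volume, given all edges outside $E(U)$. Hence, if $U_1,U_2\subset U$ have disjoint interiors,
$$\operatorname{err}_U(\mathcal E_1\cup\mathcal E_2)\le\operatorname{err}_{U_1}(\mathcal E_1)\,\operatorname{err}_{U_2}(\mathcal E_2).\tag{2}$$

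### 2.3 Substitutions

A *rule* $\tau$ is a pair of $b\times b$ arrays $\tau(A),\tau(B)$, each containing both letters. We view an array as a square divided into $b^2$ *cells*.

Fix a rational $\kappa\in(0,1/4]$. The *core* of a square of side $L$ is the concentric open square at distance $\kappa L$ from its boundary. An integer $\ell$ is *admissible* if $\kappa\ell/3$ is an integer. Set $\ell_k=\ell b^k$.

Consider nested square grids of meshes $\ell_0,\ell_1,\dots$ with integer corners. Their squares are the *tiles* of levels $0,1,\dots$. Suppose each tile has a type $A$ or $B$, and that the types of the $b^2$ subtiles of a tile of type $X$ form the array $\tau(X)$.

In a level-$0$ tile of type $X$, give every site the letter $X$, except in two corner squares of side $\kappa\ell/3$. The south-west corner square always carries $A$, and the north-east one always carries $B$. The resulting word is called a *$\tau$-word*.

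## 3. Robust substitutions

### 3.1 Statement

Let $\mathcal D$ be either $\{e_1,e_2\}$ or $\{e_1,e_2,e_1-e_2\}$. Two cells, or two tiles of the same level, are *adjacent* if their positions differ by a vector of $\pm\mathcal D$. The *support* of an adjacent pair is the smallest rectangle containing it, that is, a domino or a $2\times2$ block.

An *$X$-chain* is a sequence of distinct cells with letter $X$, consecutive ones being adjacent. It is *closed* if the last cell is adjacent to the first, and this pair then counts as consecutive. Its support is the union of the supports of its consecutive pairs. A closed chain *surrounds* an open square if the square is disjoint from the support, and the polygon through the centers of the cells has non-zero winding number around it.

**Definition.** The rule $\tau$ is *robust*, with parameters $\kappa$ and $\mathcal D$, if the following hold for each letter $X$.

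- **(R)** The array $\tau(X)$ contains two closed $X$-chains that surround its core and whose supports have disjoint interiors.
- **(L)** Take an adjacent pair of cells with letter $X$, give arbitrary letters to the other cells of its support, and apply $\tau$. The resulting rectangle contains two $X$-chains whose supports have disjoint interiors. Each goes from a cell in the closed core of the first copy of $\tau(X)$ to a cell in the closed core of the second.

**Theorem 3.** *Let $\tau$ be robust. Let $\mathcal N$ be a connected set of $N$ cells of $\tau(A)$, all with letter $A$, containing one of the chains of (R). Let $M>b$ be such that each of $\tau(A)$ and $\tau(B)$ contains a closed $B$-chain surrounding all but at most $M$ cells.*

*For every sufficiently large admissible $\ell$, there are $c,C>0$ such that the following hold for every $\tau$-word and every $\beta\in I$.*

*(a) For every square $\Lambda$ of side $R\ge1$,*
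$$c\,R^{2\log_bN}\le\langle S_\Lambda^2\rangle^0\le\langle S_\Lambda^2\rangle^+\le C\,R^{2\log_bM}.$$

*(b) Suppose there are tiles $T_0\subset T_1\subset\cdots$ of type $A$, with $T_k$ of level $k$ occupying a cell of $\mathcal N$ in $T_{k+1}$. Then $\langle\sigma_v\rangle^+>0$ for some vertex $v$.*

*(c) Suppose every vertex lies in the core of tiles of type $B$ of arbitrarily high level. Then the Gibbs measure is unique.*

### 3.2 Rings and links

Let $T$ be a tile of type $X$. A *ring* of $T$ is a closed $X$-path in $E(T)$ which avoids the core of $T$ and has non-zero winding number around it.

Let $T,T'$ be adjacent tiles of type $X$, with support $U$. A *link* between them is an $X$-path in $E(U)$ from a vertex in the core of $T$ to a vertex in the core of $T'$.

A link goes from the core of $T$ to the outside of $T$, so it meets every ring of $T$.

Let $\varepsilon_k$ be the supremum of $\operatorname{err}_T(T\text{ has a ring})$ and $\operatorname{err}_U(T,T'\text{ have a link})$, over all $\beta\in I$, all $\tau$-words, and all such tiles and pairs of level $k$.

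**Lemma 4.** *We have $\varepsilon_0\to0$ as $\ell\to\infty$.*

*Proof.* Set $s=\kappa\ell/12$. We associate a curve with each event. For a ring, take the concentric square contour at distance $8s$ from the boundary of the tile. For a link, take the segment joining the two centers, translated by $(s,s)$ if $X=A$ and by $(-s,-s)$ if $X=B$.

All sites within distance $s/2$ of this curve carry the letter $X$. For a diagonal link, this is because the segment passes through a third tile only inside the corner square, of side $4s$, that carries $X$.

By planar duality, if the ring or link is absent, then a path of the opposite type crosses a tube of width of order $s$ around the curve. So one of $O(\ell^2)$ vertices is joined by such a path to distance $c's$, inside a ball where all letters are $X$.

If $X=B$, this is an open path in the hexagonal lattice at $\beta\le\beta_2<\beta_{\rm hex}$. If $X=A$, it is an open path of the dual model. That model also lives on the hexagonal lattice, at $\beta^*\le\beta_1^*<\beta_{\rm hex}$, since $\beta_{\rm tri}^*=\beta_{\rm hex}$.

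In both cases the probability is largest when the hexagonal model is wired on the boundary of the ball. The Fact gives $\varepsilon_0\le C\ell^2e^{-c\ell}$. ∎

Call a chain of tiles *active* if each of its tiles has a ring and each consecutive pair has a link. This event depends only on the edges of its support.

**Lemma 5.** *The rings and links of an active $X$-chain form a connected set, which joins the cores of its end tiles. If the chain is closed, this set contains a closed $X$-path with non-zero winding number around every square that the chain surrounds.*

*Proof.* Each link meets the rings of both its tiles, which proves the first claim.

For the second, choose a point on the ring of each tile. Join consecutive points using the two rings and the link. This piece lies in the support of the pair, which is convex. Within that support, it can be deformed to the segment joining the two centers, with each endpoint staying in its own tile. The resulting closed path is therefore homotopic, within the support of the chain, to the polygon through the centers. ∎

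**Lemma 6.** *For $\ell$ large enough, $\varepsilon_k\le 2^{-2^k}/(64b^4)$ for all $k\ge0$.*

*Proof.* A chain in (R) or (L) has at most $4b^2$ cells. As a chain of level-$k$ tiles, it is active with error at most $8b^2\varepsilon_k$.

By Lemma 5, a ring or link of level $k+1$ exists as soon as one of the two chains provided by (R) or (L) is active. By (2),
$$\varepsilon_{k+1}\le(8b^2\varepsilon_k)^2 .$$
Thus $64b^4\varepsilon_{k+1}\le(64b^4\varepsilon_k)^2$. By Lemma 4, we can choose $\ell$ so that $64b^4\varepsilon_0\le1/2$. ∎

From now on, $\ell$ is fixed as in Lemma 6.

### 3.3 The lower bound

For a tile $T$ of type $A$ and level $k+1$, let $\mathcal G(T)$ be the event that all its subtiles in $\mathcal N$ have rings and all adjacent pairs among them have links. This event is increasing, and its error is at most $4b^2\varepsilon_k$. When it occurs, these rings and links form a connected open set $\mathcal K(T)$, which contains a ring of $T$ by Lemma 5.

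Let $T$ have type $A$ and level $n\ge1$. Consider a level-$0$ tile $S\subset T$, with ancestors $S=S_0\subset S_1\subset\dots\subset S_n=T$. Call $S$ *good* if each $S_k$, $k<n$, occupies a cell of $\mathcal N$ in $S_{k+1}$. There are $N^n$ good tiles.

For each good $S$, fix a vertex $v_S$ in its core, and a path of length $O(\ell)$ from $v_S$ to the outside of $S$. The event $\mathcal O(S)$ that this path is open has probability at least some $a=a(\ell,I)>0$.

Suppose that $\mathcal O(S),\mathcal G(S_1),\dots,\mathcal G(S_n)$ all occur. The path from $v_S$ meets the ring of $S$, which belongs to $\mathcal K(S_1)$. For $1\le k<n$, the set $\mathcal K(S_{k+1})$ contains a link starting in the core of $S_k$, and this link meets the ring contained in $\mathcal K(S_k)$. Hence $v_S$ is connected to $\mathcal K(T)$.

For two good tiles $S,S'$, the FKG inequality and Lemma 6 give
$$\langle\sigma_{v_S}\sigma_{v_{S'}}\rangle^0\ge a^2\Bigl(1-8b^2\sum_{k\ge0}\varepsilon_k\Bigr)\ge\frac{a^2}2 .$$

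Suppose $R\ge2\ell_2$, and let $n$ be the largest integer with $2\ell_{n+1}\le R$. The square $\Lambda$ contains a tile of level $n+1$, hence a tile of type $A$ and level $n$. All correlations are non-negative, so
$$\langle S_\Lambda^2\rangle^0\ge\tfrac12a^2N^{2n}\ge cR^{2\log_bN}.$$
Smaller values of $R$ only affect the constant.

In the situation of (b), the same argument connects $v_{T_0}$ to a ring of $T_n$ with probability at least $a/2$, for every $n$. Thus $\langle\sigma_{v_{T_0}}\rangle^+\ge a/2$, which proves (b).

### 3.4 The upper bound

Let $v$ be a vertex and $T$ the level-$k$ tile containing it. Say that $v$ *escapes from $T$* if an open path in $E(T)$, possibly of length zero, joins $v$ to a vertex incident to an edge outside $E(T)$. Let $m_k(v)$ be the largest probability of this event over all boundary conditions. Set
$$u_k=\sup\sum_{v\in T}m_k(v),\qquad y_k=\sup\sum_{v,v'\in T}\langle\sigma_v\sigma_{v'}\rangle^+ ,$$
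where the suprema are over $\beta\in I$, $\tau$-words and tiles $T$ of level $k$.

Let $T$ have level $k+1$. A vertex that escapes from $T$ also escapes from its own subtile, so $m_{k+1}\le m_k$. The closed $B$-chain of the hypothesis is active with error at most $8b^2\varepsilon_k$. When it is active, Lemma 5 provides a closed dual path that prevents all vertices of the surrounded subtiles from escaping. Since $T$ has at most $2\ell_{k+1}^2$ vertices,
$$u_{k+1}\le Mu_k+16b^2\ell_{k+1}^2\varepsilon_k .$$
The last term is summable in $k$ by Lemma 6. Hence $u_k\le CM^k$.

Let $v,v'$ lie in different tiles of level $k$. If they are connected to each other, or both to the boundary of a large volume, then each escapes from its tile. By the domain Markov property,
$$\langle\sigma_v\sigma_{v'}\rangle^+\le m_k(v)\,m_k(v').$$
Therefore $y_{k+1}\le b^2y_k+(b^2u_k)^2$. As $M>b$, this gives $y_k\le CM^{2k}$.

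Let $n$ be the smallest integer with $\ell_n\ge R$. Four tiles of level $n$ cover $\Lambda$. By positivity of correlations and the Cauchy–Schwarz inequality,
$$\langle S_\Lambda^2\rangle^+\le16y_n\le CR^{2\log_bM}.$$
The middle inequality of (a) is Griffiths' inequality, so (a) is proved.

Finally, let $v$ lie in the core of a tile of type $B$ and level $k$. A ring of that tile separates $v$ from infinity, so $\langle\sigma_v\rangle^+\le\varepsilon_k$. Under the hypothesis of (c), all magnetizations in the plus state vanish. The plus and minus states are stochastically ordered and then have the same marginals, so they coincide and the Gibbs measure is unique. This completes the proof of Theorem 3. ∎

## 4. A self-dual quasicrystal

### 4.1 The rule

Let $b$ be large and even, and set $t=\lfloor b^{1-x}\rfloor$. We assume $t\ge3$ and $4b(t+2)\le b^2/2$. Index the cells by $(i,j)\in\{0,\dots,b-1\}^2$. The *layer* of a cell is $\min(i,j,b-1-i,b-1-j)$.

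Define $\tau(A)$ as follows.

- In layer $0$, a cell of column $0$ or $b-1$ has letter $A$ if and only if $j$ is even. Any other cell of layer $0$ has letter $A$ if and only if $i$ is even.
- Layers $1,\dots,t$ have letter $A$.
- Layer $t+1$ has letter $B$.
- The remaining cells are filled so that there are $b^2/2$ letters $A$ in total. This is possible because at most $b^2/2$ cells have been prescribed.

Let $\tau(B)$ be obtained from $\tau(A)$ by a half-turn and the exchange of letters. Since $b$ is even, this operation preserves layer $0$. So the rule is balanced, and **the two arrays have the same layer $0$**.

Take $\kappa=3/b$ and $\mathcal D=\{e_1,e_2\}$. The closed core then consists of the layers $\ge3$. Layers $1$ and $2$ give the two chains of (R).

For (L), place two copies of $\tau(A)$ side by side. In each of the rows $4$ and $6$, the eight cells nearest to the common side have letter $A$, and the two end cells lie in layer $3$. For $\tau(B)$, use rows $3$ and $5$. For vertical pairs, use the columns with the same indices. Thus $\tau$ is robust.

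For $X\in\{A,B\}$, the cell $(3,3)$ of $\tau(X)$ has letter $X$. We can therefore choose tiles $T_0\subset T_1\subset\cdots$ of type $X$, with $T_k$ occupying this cell in $T_{k+1}$. They exhaust the plane, and so define a $\tau$-word $w_X$.

### 4.2 Proof of Theorem 1

*Point 1.* A patch of diameter at most $\ell_k$ lies in a $2\times2$ block of level-$k$ tiles. Since the nested tiles exhaust the plane, the types of this block form a subarray of $\tau^j(A)$ or $\tau^j(B)$ for some $j$. There are only $16$ possible blocks, so we can take $j\le j_0$, with $j_0$ independent of $k$ and of the word.

Every tile of level $k+j_0+1$ contains tiles of both types at each lower level, and hence contains the patch. This proves linear repetitivity. It also proves that all $\tau$-words exhausted by nested tiles have the same patches.

The operation $\dagger$ exchanges the two decorated level-$0$ tiles, and exchanges $\tau(A)$ and $\tau(B)$. So $w_X^\dagger$ is again such a word, and the claim on duals follows from (1).

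*Point 2.* Suppose that $\varphi$ depends on the letters within distance $r$ of the origin, and choose $k\ge1$ with $\ell_{k-1}\ge r$. Because layer $0$ is common to both arrays, the letters of a level-$k$ tile within distance $r$ of its boundary do not depend on its type.

Hence the sum of $\varphi(w_{z+\cdot})$ over a level-$k$ tile depends only on the type of that tile, and not on its neighbors. Call the two values $\Phi_A$ and $\Phi_B$. Since the rule is balanced, the sum over any tile of level $k+1$ equals $\frac{b^2}2(\Phi_A+\Phi_B)$. Define $\bar\varphi$ to be this number divided by $\ell_{k+1}^2$.

Tiles of level $k+1$ contained in $\Lambda$ then contribute zero. Every other such tile that meets $\Lambda$ contains an edge of the boundary $\partial\Lambda$, and contributes a bounded amount. This proves the inequality.

For the last claim, suppose that for some $j\le k$ the level-$(j-1)$ tile containing a site lies in layer $0$ of its level-$j$ tile. Then the letter of this site is unchanged under translations by $\ell_k\mathbb Z^2$. The remaining sites have density $(1-2/b)^{2k}$, which tends to zero.

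*Point 3.* Apply Theorem 3 with $\mathcal N$ equal to the union of layers $1,\dots,t$. For the closed $B$-chains, take layer $t+1$ in $\tau(A)$ and layer $1$ in $\tau(B)$. This gives
$$N=4t(b-t-2),\qquad M=4(t+2)(b-t-2).$$
Both $\log_bN$ and $\log_bM$ tend to $2-x$ as $b\to\infty$. It suffices to take $b$ large, and then $\ell$ large.

*Point 4.* The cell $(3,3)$ belongs to $\mathcal N$ and lies in the closed core. So Theorem 3(b) applies to $w_A$, and Theorem 3(c) applies to $w_B$. ∎

## 5. Random substitutions

We prove Theorem 2. Take $\kappa=1/4$ and $\mathcal D=\{e_1,e_2,e_1-e_2\}$.

First choose the $2b^2$ letters of the rule independently and uniformly. With this adjacency, each array is a sample of critical site percolation on the triangular lattice. By the Russo–Seymour–Welsh theorem [Kes], a rectangle of fixed shape is crossed in a given direction by a chain of a given letter with probability bounded below, uniformly in its size.

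**Guiding curves.** Rescale the arrays to unit squares. For each letter $X$, draw the following *$X$-curves*.

- In $\tau(X)$, draw the two square contours at distances $0.30$ and $0.35$ from the center.
- In each rectangle appearing in (L), take the segment joining the centers of the two copies of $\tau(X)$, and remove its parts within distance $0.2$ of these centers. Draw its two translates by $(s,s)$ if $X=A$, and by $(-s,-s)$ if $X=B$, for $s\in\{0.02,0.04\}$.

In $\tau(A)$, draw one more $B$-curve, the square contour at distance $0.1$ from the center.

Collect all pieces of curves that fall in copies of the same array. The $B$-pieces in $\tau(A)$ are the small central contour and two segments within distance $0.08$ of the north-east corner. The only $A$-pieces in $\tau(B)$ are two segments within distance $0.08$ of the south-west corner. In each array, the $A$-pieces are thus at positive distance from the $B$-pieces.

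Choose $\rho>0$, independent of $b$, so that the $\rho$-neighborhoods of the curves satisfy the following conditions.

- Neighborhoods of pieces with different letters are disjoint.
- The two neighborhoods serving the same instance of (R) or (L) are disjoint.
- The neighborhoods of the large contours avoid the core.
- The neighborhoods cover less than half of each array.

Let $\mathcal E$ be the event that each $X$-curve is followed by an $X$-chain supported in its $\rho$-neighborhood, as produced by a fixed finite family of overlapping crossings of rectangles much smaller than $\rho$. Each rectangle involves distinct letters of the rule, even if it straddles two copies of one array. So each crossing has probability bounded below.

The $A$-crossings are positively correlated by Harris' inequality, and so are the $B$-crossings. The two families depend on disjoint sets of letters. Hence $\mathbb P(\mathcal E)\ge c_1>0$ for all large $b$.

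On $\mathcal E$, the rule is robust. A closed chain surrounding the core has at least $2b$ cells. Indeed, $i+j$ changes by at most one per step, and must go back and forth over a range of at least $b$. Moreover, each array has a closed $B$-chain surrounding at least one cell. Theorem 3 therefore applies with $N\ge2b$ and $M=b^2-1$, and gives the bounds of Theorem 2.

**Conditioning on balance.** The event $\mathcal E$ depends on a fixed set of at most half of the cells of each array. By Chebyshev's inequality, there is a constant $K$ such that, with probability at least $c_1/2$, the event $\mathcal E$ occurs and the numbers of $A$'s and $B$'s in this set differ by at most $Kb$ in each array.

Given such an outcome, the remaining cells balance both arrays with probability at least $c/b^2$, by Stirling's formula. The total probability that both arrays are balanced is at most $C/b^2$. So $\mathbb P(\mathcal E\mid\text{balanced})\ge c_0>0$, uniformly in $b$. ∎

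## 6. Examples

The graph and the couplings entered Section 3 mainly through Lemma 4. That lemma requires the primal model to be subcritical where the letters are $B$, and the dual model to be subcritical where they are $A$. The rest used only the properties listed in Section 2.2 and a lower bound on the probability that an edge is open. The Fact holds on the square and hexagonal lattices for every $q\ge1$ [DRT]. The same proofs therefore give the following.

### 6.1 Weak modulations of the square lattice

Let $0<\epsilon<1$, and let $\beta_c$ be Onsager's critical point. Give the two edges from $z$ to $z+e_1$ and $z+e_2$ the coupling $\beta(1+\epsilon)$ if $w_z=A$, and $\beta(1-\epsilon)$ if $w_z=B$.

Then Points 2–4 of Theorem 1, and Theorem 2, hold for every compact interval
$$I\subset\Bigl(\frac{\beta_c}{1+\epsilon},\ \frac{\beta_c}{1-\epsilon}\Bigr).$$
Thus linearly repetitive models with bounded fluctuations and an intermediate phase exist arbitrarily close, in the uniform norm, to the homogeneous model.

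### 6.2 Percolation and Potts models

Let $q\ge1$, and consider the random-cluster model with constant edge parameter $p$ on $\mathsf G(w)$. The critical points of the triangular and hexagonal lattices are dual to each other, and satisfy $p_{\rm tri}(q)<p_{\rm hex}(q)$ [BD]. Let $p$ range over a compact interval strictly between them.

The bounds of Theorems 1 and 2 then hold for $\sum_{v,v'\in\Lambda}\phi(v\leftrightarrow v')$, where $\phi$ is the free or the wired measure. There is an infinite cluster with positive probability on $\mathsf G_A$, and almost surely none on $\mathsf G_B$. In particular, the phase transition of Bernoulli percolation is not sharp on the linearly repetitive isoradial graph $\mathsf G_B$.
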